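# Beyond the Lee-Huang-Yang Term for a Strong Repulsion with a Long-Range Tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of a dilute Bose gas whose repulsion has arbitrary strength, hard cores included, and decays like $r^{-s}$ with $s>3$. We prove that the energy per particle in the thermodynamic limit is given by Bogoliubov's integral with a momentum-dependent dressed amplitude, up to $O(n^{5/3-\tau})$ for every $\tau>0$. For a tail $Ar^{-s}$ with $3<s<10/3$, this determines explicit terms beyond the Lee-Huang-Yang correction, with matching upper and lower bounds. The first of them is negative, of order $n^{s/2}$, and larger than Wu's logarithmic term.

## I. Introduction and basic equations

Through the order found by Lee, Huang and Yang (LHY) [1], the energy of a dilute Bose gas contains one property of the interaction, the scattering length $a$. Cherny and Shanenko [2] recovered this expansion for a repulsion of any strength by varying the two-body density matrix. Their scheme rebuilds the Bogoliubov model [3] around a dressed amplitude, but it postulates a closure relation and does not control the remainder. Below we control the remainder in the exact many-body problem. For slowly decaying potentials, the shape of the interaction turns out to enter right after the LHY term.

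Fournais and Solovej [4] proved the LHY lower bound for radial repulsions, including hard cores and tails $r^{-s}$ with $s>4$. Their relative error is $(na^3)^{1/2+\eta}$, with $\eta=1/4640$ for hard spheres. Upper bounds were obtained in Refs. [5], and for all finite-range repulsions in Refs. [6]. Wu's next term [7], of order $n^2\ln n$ per particle, has been established as an upper bound for square-integrable potentials of finite range [8]. Shape effects have been calculated nonrigorously for short-range forces [9] and for trapped atoms with $r^{-4}$ and $r^{-6}$ tails [10]. None of these works covers $3<s<4$.

We put $\hbar^2/2m=1$ and consider bosons in a periodic cube of volume $V$:

$$H=-\sum_j\Delta_j+\sum_{i<j}\Phi(x_{ij}),\qquad x_{ij}=x_i-x_j. \tag{1}$$

The fixed potential $\Phi\ge0$ is radial and not almost everywhere zero. It is infinite for $|x|<r_c$, where $r_c\ge0$, and locally bounded for $|x|>r_c$. Outside some ball it is smooth, with

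$$|\partial^\alpha\Phi(x)|\le C_\alpha|x|^{-s-|\alpha|},\qquad s=3+\sigma>3. \tag{2}$$

The operator $H$ is the Friedrichs extension from smooth functions supported where all $|x_{ij}|>r_c$. With $E_N$ its lowest eigenvalue, $\varepsilon(n)$ denotes the standard limit [11] of $E_N/N$ as $V\to\infty$ and $N/V\to n$.

Let $\varphi=1-a/r+o(1/r)$ be the zero-energy scattering solution, so that $2\Delta\varphi=\Phi\varphi$ outside the core. Then $2\Delta\varphi$ is a positive measure of mass $8\pi a$. Its Fourier transform $\widetilde U(k)$ is the zero-density dressed amplitude of Ref. [2]. Define

$$\varepsilon_B(n)=4\pi an+\frac1{2n}\int\frac{d^3k}{(2\pi)^3}\left[\sqrt{k^4+2nk^2\widetilde U}-k^2-n\widetilde U+\frac{n^2\widetilde U^2}{2k^2}\right]. \tag{3}$$

**Theorem.** *For every $\tau>0$, as $n\to0$,*

$$\varepsilon(n)=\varepsilon_B(n)+O(n^{5/3-\tau}). \tag{4}$$

*If $\Phi=Ar^{-3-\sigma}$ outside a ball, with $A>0$ and $0<\sigma<1/3$, then*

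$$\frac{\varepsilon(n)}{4\pi an}=1+\frac{64}{\sqrt\pi}\sqrt{na^3}\sum_{0\le m<1/(3\sigma)}\binom{(5+m\sigma)/2}{m}I(m\sigma)(-\Lambda)^m+O(n^{2/3-\tau}), \tag{5}$$

*where*

$$I(t)=-\frac{\Gamma(2+\frac t2)\,\Gamma(-\frac52-\frac t2)}{4\sqrt\pi},\qquad \Lambda=\frac A{2a}\,\frac{\Gamma(1-\sigma)\cos(\pi\sigma/2)}{\sigma(1+\sigma)}\,(16\pi an)^{\sigma/2}. \tag{6}$$

Since $I(0)=2/15$, the term $m=0$ is the LHY correction. The terms $m\ge1$ are new.

Integrals of the form (3) are familiar from Bogoliubov theory and occur inside the proofs in Refs. [4,5]. The point here is their accuracy for a long tail. We borrow the Jastrow factor with its phonon part [12], integration by parts in the manner of Stein [13], differential inequalities obtained by removing particles [14], and a Bochner identity for birth-and-death processes [15]. Bose-Einstein condensation is not assumed.

## II. The Bogoliubov model in Jastrow form

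Put $\kappa=\sqrt n$ and $\xi=1/\kappa$, and fix $0<\delta<1/100$. We use the lengths

$$d\asymp\kappa^{-2/3},\qquad R=\kappa^\delta\xi,\qquad \ell=\kappa^{-1/9}\xi,\qquad \ell'=\kappa^{-\delta}\ell,$$

with $R/d$ a power of two.

The notation $X\prec Y$ means $|X|\le C_\tau\kappa^{-\tau}Y$ for every $\tau>0$, at small $n$ and all large $V$. Terms that are $O(\kappa^M)$ for every $M$ are *negligible* and are omitted. We also omit the terms, vanishing as $V\to\infty$, that distinguish products of periodized kernels from periodized products.

A tilde denotes the Fourier transform, and $\langle x\rangle=(1+x^2)^{1/2}$. A *bump* of width $r$ and height $t$ is a kernel $tf(x/r)$, with $f$ in a fixed bounded subset of the Schwartz class. Let $0\le\chi\le1$ be smooth and radial, equal to 1 for $k\le1$ and to 0 for $k\ge2$. The multiplier $\chi(rk)$ is denoted by $\Pi_r$, and $P_r=\Pi_r-\Pi_{2r}$. Sums over $r$ run over the dyadic values $2^jR$.

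Let $v$ be a smooth radial function equal to $-\ln\varphi$ outside a fixed ball, and let $u_c=-\ln\varphi-v$. The radial scattering equation gives $|\partial^\alpha v|\le C\langle x\rangle^{-1-|\alpha|}$. At large distances $G=-2\Delta v$ equals $\Phi-2|\nabla v|^2$. Thus $\widetilde G$ is continuous, $\widetilde G(0)=8\pi a$, and $|\partial^\alpha\widetilde G|\le Ck^{-|\alpha|}\langle k\rangle^{-M}$. Since $1-\varphi-v=O(r^{-2})$, with the corresponding derivative bounds,

$$|\widetilde G-\widetilde U|\le C\min(k,1). \tag{7}$$

Our Jastrow factor is $e^{-u_c-u}=\varphi e^{\zeta}$, where

$$\widetilde u=(1-\chi(\ell k))^2\,\frac{2\widetilde v}{1+\sqrt{1+4n\chi(dk)^2\widetilde v}},\qquad \widetilde v=\frac{\widetilde G}{2k^2},\qquad \zeta=v-u. \tag{8}$$

Split $u$ into short, middle and long parts:

$$u_s=(1-\Pi_d)u,\qquad u_m=(\Pi_d-\Pi_R)u,\qquad u_l=\Pi_Ru,\qquad u_>=u_m+u_l.$$

Write $h=-\nabla u$, and likewise with any subscript.

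Differentiating Eq. (8) shows that, for $r\ge1$, $P_ru$ is a bump of width $r$ and height $\min(r^{-1},\xi r^{-2})$. It vanishes for $r>2\ell$, and the rest of $u$ is a bump of width and height 1. Similarly $P_r\zeta$ has height $\min(nr,r^{-1})$ and vanishes for $r\le d/4$. Summation gives, for $u$ and each of its parts,

$$|\partial^\alpha u|\le C\langle x\rangle^{-1-|\alpha|},\qquad \|h\|_1\prec\xi,\qquad \|\nabla h\|_1\prec1. \tag{9}$$

These kernels decay rapidly beyond $\ell$, and $u_s$ decays rapidly beyond $d$. Also $|\zeta|\le C\kappa$, and $\partial^\alpha\zeta\prec\min(n|x|^{1-|\alpha|},|x|^{-1-|\alpha|})$ for $|\alpha|=1,2$.

A *state* is a normalized sequence $\Psi=(\Psi_N)$ of nonnegative, symmetric, translation-invariant functions of finite energy. Let $\mathbb E$ denote expectation with respect to $\Psi^2$, and put $\overline X=\mathbb EX/(nV)$. Define

$$B_j=\sum_{k\ne j}(h+h_c)(x_{jk}),\qquad \mathcal F=\frac1{nV}\sum_j\|(\nabla_j-B_j)\Psi\|^2 .$$

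For smooth vector fields $Y_j$ on configuration space, integration by parts gives

$$\mathbb E\sum_j(\operatorname{div}_jY_j+2B_j\cdot Y_j)=-2\sum_j\int\Psi\,Y_j\cdot(\nabla_j-B_j)\Psi. \tag{10}$$

Expanding $\mathcal F$ and using the scattering equation, we get the exact identity

$$\frac{\langle H\rangle}{nV}=\mathcal F+\frac12\overline{\sum_{j\ne k}W(x_{jk})}-\overline{{\sum_{j,k,l}}'(h+h_c)(x_{jk})\cdot(h+h_c)(x_{jl})}. \tag{11}$$

The prime means distinct indices, and

$$W=-2\Delta\zeta+W_1-4h_c\cdot\nabla\zeta,\qquad W_1=2|\nabla v|^2-2|\nabla u|^2=2\nabla\zeta\cdot\nabla(v+u).$$

Both identities hold for functions supported away from the cores, and extend by the Hardy inequality (17) below.

The preceding bounds imply

$$W_1\prec n\langle x\rangle^{-2},\qquad \|W_1\|_1\prec\kappa,\qquad \|\nabla W_1\|_1\prec n. \tag{12}$$

The choice (8) was made so that

$$2k^2\widetilde\zeta=2nk^2\widetilde u_>^{\,2}+\widetilde W_0, \tag{13}$$

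where $\widetilde W_0$ vanishes for $k\ge2/\ell$ and otherwise lies between $\chi(\ell k)\widetilde G$ and $\widetilde G$. The first term in Eq. (13) will cancel the mean-field part of the three-body sum in Eq. (11).

## III. A dilute Bose gas with a power-law tail

The constant that will emerge from Eq. (11) is

$$4\pi an+\frac n2\int W_1=4\pi an+n\int\frac{d^3k}{(2\pi)^3}k^2(\widetilde v^{\,2}-\widetilde u^{\,2})=\varepsilon_B+O(n^{5/3}). \tag{14}$$

To check the last equality, first omit both cutoffs in Eq. (8). Then $\widetilde v-\widetilde u=n\widetilde u^2$, and the expression is exactly (3) with $\widetilde G$ in place of $\widetilde U$. The cutoff at $\ell$ changes it by $O(\ell^{-3})$, because $nk^2\widetilde u^2\le\widetilde G/2$ there. The cutoff at $d$ changes it by $O(n^2\int_{k>1/d}k^{-4}d^3k)=O(n^2d)$.

Finally, the derivative of the bracket in Eq. (3) with respect to $n\widetilde U$ is $O(\min(n/k^2,n^2/k^4))$. A change of amplitude bounded as in Eq. (7) therefore costs $O(n^2|\ln n|)$.

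Let us derive Eq. (5) from Eq. (4). For the stated tail, $\Phi\varphi=Ar^{-3-\sigma}+O(r^{-4-\sigma})$, whence

$$\widetilde U(k)=8\pi a-Ac_\sigma k^\sigma+O(k),\qquad c_\sigma=4\pi\int_0^\infty\Big(1-\frac{\sin r}r\Big)\frac{dr}{r^{1+\sigma}}=\frac{4\pi\Gamma(1-\sigma)\cos\frac{\pi\sigma}2}{\sigma(1+\sigma)}.$$

The $O(k)$ term, and all momenta above a small fixed constant, contribute $O(n^2|\ln n|)$. Put $k=k_0q$ with $k_0^2=16\pi an$. The remaining integral is $k_0^5(4\pi^2n)^{-1}\int q^2F(q,1-\Lambda q^\sigma)\,dq$, where

$$F(q,y)=\sqrt{q^4+q^2y}-q^2-\frac y2+\frac{y^2}{8q^2}.$$

Scaling and the analytically continued beta integral give

$$\int_0^\infty q^{2+t}F(q,y)\,dq=y^{(5+t)/2}I(t),\qquad 0\le t<1.$$

Expand $F$ about $y=1$, with remainder of order $M=\lceil1/(3\sigma)\rceil$. Each coefficient follows by differentiating the last formula, and extending its integral to infinity costs $O(n^2)$ in the energy. The $y$-derivatives of $F$ are $O(\min(q^{-2},q^{-4}))$ and $M\sigma<1$, so the remainder is $O(\Lambda^M)=O(n^{1/6})$. This yields Eq. (5).

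For general $\Phi$, Eq. (2) gives $\widetilde U=8\pi a+O(k^{\min(\sigma,1/3)})$. Hence the LHY formula holds for every $s>3$. For $s\ge10/3$ its relative error is $O(n^{2/3-\tau})$.

## IV. The strong-coupling regime

It remains to prove Eq. (4).

### A. Correlation bounds

Call a state *admissible* if its correlation functions $n_m$ satisfy

$$n_m\le C_mn^m,\qquad \int_{\mathcal Q}|h_c(x_{12})|^2n_m\le C_mn^m, \tag{15}$$

for all $m$ and all unit cubes $\mathcal Q\subset\mathbb R^{3m}$. The second condition is for $m\ge2$, and the constants are independent of $n$ and $V$.

**Lemma 1.** *For $\mu=8\pi an$, the operator $H-\mu N$ has an admissible ground state.*

*Proof.* In a cube of large side $b$, Sobolev's inequality gives $\|\phi-\phi_{\rm av}\|_6\le C\|\nabla\phi\|_2$. For any point $y$ of the cube it follows that

$$\int\big(|\nabla\phi|^2+\Phi(x-y)\phi^2\big)\ge cb^{-3}\int\phi^2 .$$

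Thus $E_N\ge cb^{-3}(N-V/b^3)$, and $E_N-\mu N$ attains its minimum. Take a nonnegative minimizer and average its square over translations. This does not raise the energy.

Use the Schrödinger equation and $E_{N-m}\ge E_N-m\mu$. For smooth $g$ this gives

$$\int\sum_{i\le m}\Big(|\nabla_i(g\Psi)|^2+\sum_{k>i}\Phi(x_{ik})g^2\Psi^2\Big)\le\int\Big(m\mu g^2+\sum_j|\nabla_jg|^2\Big)\Psi^2. \tag{16}$$

Let $f$ be the periodization of $e^{-\langle x/\xi\rangle}$, and let $Z=\sum_jf(x_j)$. Choose $m=1$ and $g^2=f(x_1)Z^p$, so that $\sum_j|\nabla_jg|^2\le C_png^2$. Partition space into cubes of side $b$. Particles that are alone in their cubes contribute at most $C(\xi/b)^3$ to $Z$. Summing Eq. (16) over the distinguished particle therefore gives

$$cb^{-3}\,\mathbb E\big[Z^p(Z-C(\xi/b)^3)\big]\le C_pn\,\mathbb EZ^{p+1}.$$

Take $b^{-3}$ to be a large multiple of $n$. Induction yields $\mathbb EZ^p\le C_p(n\xi^3)^p$.

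Next choose $g=g(x_1,\dots,x_m)$. Equation (16) then implies $-\Delta n_m\le2m\mu n_m$ weakly. The mean-value inequality on balls of radius $\xi$, together with the moment bound, gives $n_m\le C_mn^m$.

With a unit-scale cutoff $g$, Eq. (16) also bounds the local energy by $Cn^m$. The second condition in (15) follows from

$$\int|\nabla\ln\varphi|^2\phi^2\le C\int(|\nabla\phi|^2+\Phi\phi^2), \tag{17}$$

which is a consequence of $\int|\nabla\phi-\phi\nabla\ln\varphi|^2=\int(|\nabla\phi|^2+\frac12\Phi\phi^2)$. ∎

In parts B to D the state is any admissible one. Introduce

$$\nu=n^{-1}\sum_j\delta_{x_j},\qquad \theta=\nu-1.$$

For a random field, $\|F\|_p^p=\mathbb E|F(x)|^p$. For a quantity attached to particles, $\|S\|_p^p=\overline{\sum_j|S_j|^p}$. Kernels carry the usual Lebesgue norms. We use three consequences of (15).

(i) An average $\omega*\nu$, with a normalized weight of width $\gtrsim d$, has bounded moments of all orders. It is thus at most $\kappa^{-\tau}$ outside an event of negligible probability, and such factors can be dropped in $\prec$ estimates.

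(ii) A field with spectrum in $k\lesssim1/d$ satisfies $|F|^p\le C\omega*|F|^p$ with such a weight. By (i), its norm over particle positions is $\prec$ its norm as a field.

(iii) Let $S_j=\sum' t(x_{k_1}-x_j,\dots,x_{k_m}-x_j)$, with indices other than $j$, where $t$ decays rapidly beyond $d$. Then

$$\|S\|_p\prec n^{m/p}\|t\|_p. \tag{18}$$

To see this, restrict to distances below $\kappa^{-\tau}d$. Then $|S_j|^p\le\mathcal N_j^{p-1}\sum'|t|^p$, where $\mathcal N_j$ counts the terms. Expand an integer power of $\mathcal N_j$ in distinct indices. By (15), each new index costs $C\kappa^{-3\tau}$. An extra factor $\omega*\nu$ is handled in the same way. For $p\le2$, a factor $h_c$ counts as a bounded kernel of compact support.

### B. Density fluctuations

Put $\theta_r=P_r\theta$ and $\theta_*=\Pi_{4R}\theta$, so that $\theta=\theta_*+\sum_{r\le2R}\theta_r$. We first mark the regions where $\theta_*$ is unusually large.

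Let $w=c\ell'^{-3}\langle x/\ell'\rangle^{-8}$ have integral one. Let $0\le\eta_0\le1$ be smooth, equal to 0 below 1 and to 1 above 2, with $|\eta_0'|\le C\sqrt{\eta_0}$. Define

$$Q=w*\theta_*^2,\qquad Q_0=\kappa^{1-4\delta},\qquad \eta_1=\eta_0(Q/Q_0),\qquad \eta=w*\eta_1,$$

$$\mathcal B=\mathbb E[\eta\theta_*^2]=\mathbb E[\eta_1Q]\ge Q_0\,\mathbb E\eta. \tag{19}$$

All errors will be measured by

$$\mathcal G=\mathcal F+n\mathcal B+\kappa^{10/3-20\delta},\qquad \gamma=(\mathcal G/n)^{1/4}\ge\kappa^{1/3-5\delta}.$$

A term is called *small* if it is $\prec\kappa^{\delta/2}\mathcal G$. In particular $\kappa^{10/3}$, $\kappa^3\gamma$, $\kappa^{8/3-2\delta}\gamma^2$ and $\kappa^{5/2}\gamma^3$ are small.

Each of $F=Q,\ \eta,\ 1-\eta$ is $w$ convolved with a nonnegative function. Hence

$$|\partial^\alpha F|\le C\ell'^{-|\alpha|}F,\qquad F(y)\le C\langle(x-y)/\ell'\rangle^8F(x). \tag{20}$$

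The Cauchy-Schwarz inequality gives $\theta_*^2\le C(\ell'/R)^3Q$. If $Q(x)=tQ_0$ with $t$ large, then $\eta_1=1$ within a distance $ct^{1/8}\ell'$ of $x$, so that $1-\eta(x)\le Ct^{-5/8}$. Therefore

$$(1-\eta)|\theta_*|\le C\kappa^{1/3-5\delta},\qquad \mathbb E\theta_*^2=\mathbb EQ\le2Q_0+\mathcal B. \tag{21}$$

For each of the subscripts $m,l,>$, let $b=n\,h*\theta$ with that subscript. Put

$$B_j^s=\sum_{k\ne j}(h_s+h_c)(x_{jk}),\qquad J_s=n^{-1}\sum_j\delta_{x_j}B_j^s,\qquad J_m=\theta b_m,\qquad J_l=\theta b_l.$$

With $J=J_s+J_m+J_l$, the force density is $n^{-1}\sum_j\delta_{x_j}B_j=b_>+J$.

**Lemma 2.** *Let $d\le r\le2R$, and let $\omega$ be a bump of width $r$ and height $r^{-3}$, with spectrum in $k\lesssim1/r$. Fix $\tau>0$ and put $\lambda=\kappa^{-\tau}(nr^3)^{-1/2}$. Then*

$$\|\theta_*\|_4\prec\gamma,\qquad \|\theta_r\|_4\prec\gamma\xi/r, \tag{22}$$

$$\|\omega*J_s\|_2+\|\omega*J_m\|_2\prec r^{-1}\kappa^{3\delta/2}\gamma^2,\qquad \|\omega*J_l\|_2\prec r^{-1}\kappa^\delta\gamma^2, \tag{23}$$

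$$\|\theta_r\mathbf 1_{|\theta_r|>\lambda}\|_2\prec\kappa^\delta\gamma^2. \tag{24}$$

*Proof.* Equation (21) and rule (i) give $\|\theta_*\|_4^4\prec\mathcal B+\gamma\|\theta_*\|_4^3$. This proves the first bound. Set

$$\beta=\kappa^{1/3}+\max_{d\le r\le2R}(r/\xi)\|\theta_r\|_4.$$

By (i), the bound $\|\theta_r\|_4\le C\beta\xi/r$ also holds for all $r\asymp d$.

Since $h_s+h_c$ is odd, $\omega*J_s$ contains only differences of $\omega$ between the two members of a pair. Such a difference gains a factor $|x_{jk}|/r$. Equation (18), with $t=|x||h_s+h_c|$, then gives $\|\omega*J_s\|_2\prec(rd)^{-1}\le Cr^{-1}\beta^2$.

In $J_m$ and $J_l$, decompose both factors $\theta$. A piece $\theta_{r'}$ contributes $O(\kappa\beta)$ to $\|b\|_4$. The piece $\theta_*$ contributes $\prec\kappa\gamma$ to $\|b_l\|_4$ and nothing to $b_m$. Hölder's inequality handles all products in which both widths are $\gtrsim r$.

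A remaining product survives convolution with $\omega$ only if its widths satisfy $r_1\asymp r_2\ll r$. Adding the product with the two pieces interchanged gives

$$n\iint(\omega(x)-\omega(y))\,h'(x-y)\,\theta_{r_1}(x)\theta_{r_2}(y),$$

where $h'$ is an odd bump of width $r_1$ and height $r_1^{-2}$. Its $L^2$ norm is at most $Cnr_1^2r^{-1}\|\theta_{r_1}\|_4\|\theta_{r_2}\|_4\le Cr^{-1}\beta^2$. There are only $O(|\ln\kappa|)$ scales, so

$$\|\omega*J_s\|_2+\|\omega*J_m\|_2\prec r^{-1}\beta(\beta+\gamma),\qquad \|\omega*J_l\|_2\prec r^{-1}\beta(\beta+\gamma)+\kappa\gamma^2. \tag{25}$$

Now let $Z=\theta_r(0)$, and let $p_r$ be the kernel of $P_r$. Define $y=\nabla f$ by $\Delta(f+2nu_>*f)=p_r$. Then $y$ is a bump of width $r$ and height $r^{-2}$. Apply Eq. (10) to

$$Y_j=\Theta(Z)\,y(x_j),\qquad \Theta(z)=\frac{z^{2p+1}}{\lambda^{2p}+z^{2p}}.$$

The divergence of $y$ and the force $b_>$ together give $nZ\Theta(Z)$. The other terms come from $J$, from differentiating $Z$, and from the right-hand side of Eq. (10). For the last one, use Cauchy-Schwarz with weight $|y(x_j)|$ and translation invariance. The result is

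$$\mathbb E[Z\Theta]\prec\|\Theta\|_2\big(\|y*J\|_2+r\sqrt{\mathcal F}\big)+(nr^3)^{-1}\mathbb E\Theta'.$$

We have $0\le\Theta'\le(2p+1)\Theta/Z$. On $|Z|\ge\kappa^{\tau/2}\lambda$, the last term is absorbed on the left. On the complement it is smaller than any prescribed power of $\kappa$ once $p$ is large. Also $\Theta^2\le Z\Theta$, and $Z^2\le2Z\Theta$ for $|Z|>\lambda$. Thus

$$\|Z\mathbf 1_{|Z|>\lambda}\|_2\prec\beta(\beta+\gamma)+\kappa^\delta\gamma^2. \tag{26}$$

By (i), $\|\theta_r\|_4^2$ is $\prec$ the right-hand side of Eq. (26) plus $(nr^3)^{-1}$. Multiply by $(r/\xi)^2\le4\kappa^{2\delta}$ and maximize over $r$:

$$\beta^2\prec\kappa^{2/3}+\kappa^{2\delta}\beta(\beta+\gamma)+\kappa^{3\delta}\gamma^2 .$$

Hence $\beta\prec\kappa^{3\delta/2}\gamma$. Substitution in Eqs. (25) and (26) completes the proof. ∎

Define $\mathcal C(K)=n\,\mathbb E[\nu\,K*\theta]$. Suppose that $K$ has spectrum in $k\lesssim1/d$, with $\|\nabla K\|_1\prec t$ and $\|K\|_1\prec t\xi$. Its dyadic pieces then have $L^1$ norms $\prec tr$. Equation (22), together with $\mathbb E\theta=\mathbb E\theta_*$ and $\gamma\gtrsim d/\xi$, gives

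$$\|K*\theta\|_4\prec t\xi\gamma,\qquad \mathcal C(K)\prec t\gamma^2/d. \tag{27}$$

In particular $\|b_>\|_4\prec\kappa\gamma$.

### C. Reduction of the energy

Put $\mathcal I=\frac n2\mathbb E[\theta\,W_0*\theta]\ge0$ and $\mathcal K=\mathbb E[\theta|b_l|^2]$.

**Lemma 3.** *Up to a small term,*

$$\frac{\langle H-\mu(N-nV)\rangle}{nV}=\varepsilon_B+\mathcal F+\mathcal I-\mathcal K. \tag{28}$$

*Proof.* We estimate the terms of Eq. (11) in turn.

*Pair terms.* The potential $W_0$ contributes $4\pi an+\mu\,\mathbb E\theta+\mathcal I+O(\ell^{-3})$. By Eq. (12), both $n\|(1-\Pi_d)W_1\|_1$ and the diagonal value $\Pi_dW_1(0)$ are $\prec\kappa^{10/3}$. The rest of the contribution of $W_1$ is

$$\tfrac n2(1+\mathbb E\theta)\int W_1+\tfrac12\mathcal C(\Pi_dW_1).$$

By Eqs. (22) and (27), this equals $\frac n2\int W_1$ up to small terms. Equation (14) then supplies $\varepsilon_B$.

*Core terms.* The pair term $h_c\cdot\nabla\zeta$ and the three-body term $h_c\cdot h_c$ are $\prec n^2$ by (15). In the mixed three-body term, oddness of $h_c(x_{jk})$ replaces $h(x_{jl})$ by half of $h(x_{jl})-h(x_{kl})$. By Eq. (9), this term is also $\prec n^2$.

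*Short-range part.* The three-body terms containing $h_s$ add up to $\overline{\sum_k\operatorname{div}_k(Y'_k+Y''_k)}$, where

$$Y'_k={\sum_{j,l\ne k}}'u_s(x_{kj})h_s(x_{jl}),\qquad Y''_k=2\sum_{j\ne k}u_s(x_{kj})\big[b_>(x_j)-h_>(x_{jk})\big].$$

Let $S_k=\sum_{j\ne k}|u_s(x_{kj})|$, and let $D=d^{-2}+d^{-3}\langle\cdot/d\rangle^{-4}*|b_>|$. Then $Y''_k\prec S_kD(x_k)$ and $\|D\|_4\prec\kappa\gamma$. Equation (18) gives

$$\|S\|_2\prec d^{-1},\qquad \|S\|_4\prec\kappa^{1/2},\qquad \|Y'\|_{4/3}\prec d^{-3},\qquad \|Y'\|_2\prec\kappa^{5/3}.$$

After division by $nV$, the right-hand side of Eq. (10) is $\prec\kappa\gamma^2(\kappa^{5/3}+\kappa^{3/2}\gamma)$, which is small. The force terms are bounded as follows.

- The terms $b_>\cdot Y'$ and $b_>\cdot Y''$ contribute $\prec\kappa^3\gamma$ and $\prec\kappa^{8/3}\gamma^2$.
- In $B^s\cdot Y'$, let $i$ be the summation index in $B^s$. The cases $i=j$, $i=l$ and $i\notin\{j,l\}$ each give $\prec n^2d$ by Eq. (18).
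- In $B^s\cdot Y''$, the terms $i\ne j$ give $\prec d^{-3}\|D\|_4$ by Eq. (18) with $p=4/3$.
- For $i=j$, the part with $h_>$ is $\prec nd^{-2}$. In the other part $u_s(h_s+h_c)$ is odd, so only differences of $b_>$ occur. Since $\nabla b_>\prec n$ in every moment, this part is $\prec\kappa^{10/3}$.

All these terms are small.

*Middle part.* For smooth even $f$ and odd $h'$, put $h_f=-\nabla f$, $b_f=nh_f*\theta$ and $b'=nh'*\theta$. Define

$$\mathcal T(f,h')=\overline{{\sum_{j,k,l}}'h_f(x_{jk})\cdot h'(x_{jl})-n\sum_{k\ne l}\int h_f(x-x_k)\cdot h'(x-x_l)\,dx}.$$

Restoring the diagonal terms shows that

$$\mathcal T(f,h')=\mathbb E[\theta\,b_f\cdot b']-\mathcal C(h_f\cdot h'). \tag{29}$$

By Eq. (13), what is left of Eq. (11) is $-\mathcal T(u_m,h')-\mathcal T(u_l,h_l)$, with $h'=h_m+2h_l$.

For $d\le r\le R/2$, define $f$ and $f_1=nu_>*f$ by $f+2f_1=P_ru$. These are bumps of width $r$, with heights $1/r$ and $nr$. Take

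$$Y_k={\sum_{j,l\ne k}}'f(x_{kj})h'(x_{jl})-n\sum_{l\ne k}\int f(x_k-x)h'(x-x_l)\,dx.$$

Then $\overline{\sum_k\operatorname{div}_kY_k}=\mathcal T(f,h')$. Moreover $Y_k=Y^0(x_k)-Y^1(x_k)$, with

$$Y^0=nf*(\theta b'),\qquad Y^1=n[(f(0)-f)h']*\theta.$$

Equations (23) and (27) give $\|Y^0\|_2\prec nr\kappa^\delta\gamma^2$ and $\|Y^1\|_4\prec\kappa\gamma/r$. Hence the right-hand side of Eq. (10) is small. So is the term $B\cdot Y^1$, since $\|B\|_{4/3}\prec\kappa\gamma$.

By Eq. (23), $\mathbb E[J\cdot Y^0]\prec\kappa^{2\delta}\mathcal G$. The last force term is

$$\mathbb E[b_>\cdot Y^0]=\mathbb E[\theta\,b_{f_1}\cdot b']=\mathcal T(f_1,h')+\mathcal C(h_{f_1}\cdot h').$$

Here $\mathcal C$ is small, by Eq. (27) with $t=n$. Equation (10) thus says that $\mathcal T(f+2f_1,h')$ is small. Summing over $r$ shows that $\mathcal T(u_m,h')$ is small.

*Long-range part.* By Eq. (29), $\mathcal T(u_l,h_l)=\mathcal K-\mathcal C(|h_l|^2)$. The last term is small, by Eq. (27) with $t=R^{-2}$. ∎

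### D. Large fluctuations

The cubic term $\mathcal K$ matters only where $\eta$ is appreciable. There it is compensated by $\mathcal F$.

**Lemma 4.** *We have $\mathcal K\prec n\mathcal B+\kappa^\delta\mathcal G$. Moreover, for a fixed $c>0$ and up to a small term,*

$$\mathcal F+\mathcal I-\mathcal K\ge cn\mathcal B. \tag{30}$$

*Proof.* Let $\theta^+=\Pi_{R/8}\theta$. Equations (19) and (24) imply

$$n\,\mathbb E[\eta(\theta^+-\theta_*)^2]+n\,\mathbb E|\theta^+-\theta_*|^3\prec\kappa^\delta\mathcal G. \tag{31}$$

Indeed, $R^{-3}\mathbb E\eta\le\kappa^\delta n\mathcal B$ and $n(nR^3)^{-3/2}\le\kappa^\delta\mathcal G$. In particular $n\,\mathbb E[\eta(\theta^+)^2]\prec n\mathcal B+\kappa^\delta\mathcal G$.

By Eq. (20), $\eta-\Pi_R\eta$ is uniformly negligible, together with its derivatives. A field tested against $\eta b_l$ or $\eta|b_l|^2$ can therefore be replaced by its image under $\Pi_{R/8}$.

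Call $K$ *regular* if $|\partial^\alpha\widetilde K|\le C_\alpha k^{-|\alpha|}$, and $\widetilde K$ is constant for $k\le1/\ell$ and vanishes for $k\gg1/R$. Then $\int|K|\langle x/\ell\rangle^M\prec1$. The fields $\xi b_l$, $\xi\Pi_{R/8}b_>$ and $\xi^2\operatorname{div}b_l$ are regular kernels applied to $\theta^+$. By Eq. (20),

$$\mathbb E[F|K*\theta^+|^p]\prec\mathbb E[F|\theta^+|^p],\qquad F=\eta,\ 1-\eta .$$

Hölder's inequality and Eqs. (21) and (31) now give

$$\mathbb E[(1-\eta)\theta|b_l|^2]\prec n\,\mathbb E[(1-\eta)|\theta^+|^3]\prec\kappa^\delta\mathcal G. \tag{32}$$

By (i), $\mathbb E[\eta\theta|b_l|^2]\prec n\,\mathbb E[\eta(\theta^+)^2]$. This proves the first assertion.

For the second, expand $\sum_j\|(\nabla_j-B_j+\eta b_l(x_j))\Psi\|^2\ge0$:

$$\mathcal F\ge\overline{\sum_j\big[\operatorname{div}_j(\eta b_l)+2\eta B_j\cdot b_l-\eta^2|b_l|^2\big](x_j)}.$$

The derivative $\operatorname{div}_j$ also acts on the dependence of the two fields on particle $j$. For $b_l$ this produces $O(R^{-3})\eta$, which is small by Eq. (19). For $\eta$, Cauchy-Schwarz in the definition of $Q$ bounds this derivative by

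$$C\sqrt\eta\;Q_0^{-1/2}n^{-1}\ell'^{-3/2}R^{-5/2}\le C\kappa^{5/3}\sqrt\eta .$$

Since $\mathbb E[\eta|b_l|^2]\prec\mathcal G$, its contribution is small as well. By Eq. (23), so is

$$\mathbb E[(J_s+J_m)\cdot\eta b_l]\prec R^{-1}\kappa^{3\delta/2}\gamma^2\sqrt{\mathcal G}=\kappa^{\delta/2}\mathcal G.$$

Next use $2\eta\theta-\nu\eta^2\ge\eta\theta-\eta$, Eq. (32), and $\mathcal I\ge2\pi an\,\mathbb E[\eta(\Pi_\ell\theta)^2]$. Up to small terms,

$$\mathcal F+\mathcal I-\mathcal K\ge\mathbb E\big[\eta\big(\theta^+\operatorname{div}b_l+(2\Pi_{R/8}b_>-b_l)\cdot b_l+2\pi an(\Pi_\ell\theta)^2\big)\big]. \tag{33}$$

We have dropped the term with $\nabla\eta$, which is $\prec(\xi/\ell')\mathcal G$.

Regular kernels can be moved through $\eta$. Indeed, Eq. (20) gives

$$|\eta(x)-\eta(y)|\le C\frac{|x-y|}{\ell'}\Big\langle\frac{x-y}{\ell'}\Big\rangle^{12}\sqrt{\eta(x)\eta(y)}.$$

With translation invariance, this shows that moving a kernel from one factor to the other costs $\prec(\ell/\ell')\mathcal G=\kappa^\delta\mathcal G$. The right-hand side of Eq. (33) thus becomes $n\,\mathbb E[\eta\,\theta^+\,K*\theta^+]$, where

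$$\widetilde K=k^2\widetilde u_l(1+2n\widetilde u_>-n\widetilde u_l)+2\pi a\chi(\ell k)^2 .$$

For $k\le1/R$, Eq. (8) shows that $\widetilde K\ge2\pi a[(1-\chi(\ell k))^4+\chi(\ell k)^2]\ge2c$. Write

$$\widetilde K=c\chi(4Rk)^2+\widetilde K_1^2+\widetilde K_2,\qquad \widetilde K_1=\chi(2Rk)\sqrt{\widetilde K-c\chi(4Rk)^2}.$$

Both $K_1$ and $K_2$ are regular, and $K_2*\theta_*=0$. After moving kernels again, the first summand gives $cn\mathcal B$ and the second a nonnegative square. The third is small by Cauchy-Schwarz and Eq. (31). ∎

### E. The lower bound

Apply Lemmas 3 and 4 to the ground state of Lemma 1, and fix $\tau<\delta/6$. The first assertion of Lemma 4 gives

$$\mathcal F+\mathcal I-\mathcal K\ge\mathcal F-C\kappa^{-\tau}n\mathcal B$$

up to a small term. Average this with Eq. (30), using the weights $\kappa^{2\tau}$ and $1-\kappa^{2\tau}$. For small $n$, the left-hand side of Eq. (28) is then at least

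$$\varepsilon_B+\kappa^{2\tau}(\mathcal F+n\mathcal B)-C\kappa^{\delta/2-\tau}\mathcal G\ \ge\ \varepsilon_B-\kappa^{10/3-20\delta}.$$

This state minimizes $H-\mu N$ over all $N$, so the same bound holds in the sectors with $N/V\to n$. Hence $\varepsilon\ge\varepsilon_B-\kappa^{10/3-20\delta}$.

### F. The upper bound

We need an admissible state with mean density $n$, negligible $\mathcal F$ and $\mathcal B$, and $\mathcal I=O(\ell^{-3})$. We take the Jastrow state and soften its long-range part at large fluctuations. Define

$$\widetilde\omega_1=\chi(Rk)\sqrt{n\widetilde u},\qquad \omega_2=C_0\kappa R^{-2}\langle x/R\rangle^{-4},$$

$$u_+=u_c+u-n^{-1}\omega_1*\omega_1+n^{-1}\omega_2*\omega_2 .$$

For a large fixed $C_0$ we have $u_+\ge0$. For $|x|\le R$ this follows from $u_c+u\ge-\zeta\ge-C\kappa$ and $|\Pi_R^2u|\le C/R$. For $|x|\ge R$ it follows from $|(1-\Pi_R^2)u|\le CR^{-1}\langle x/R\rangle^{-4}$. Dyadic summation also gives

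$$\int(1-e^{-2u_+})\le CR^2,\qquad \|\omega_1\|_1\le C\kappa^{-1/18},\qquad \|\omega_2\|_1\le C\kappa^\delta,$$

$$\|\omega_i\|_2^2\le Cn/R,\qquad \|\omega_i\|_\infty\le C\kappa/R^2. \tag{34}$$

Choose an even function $\Xi$ equal to $y^2/2$ for $|y|\le\kappa^{1/4}$, with $|\Xi'|\le2\kappa^{1/4}$, $0\le\Xi''\le1$ and $|\Xi'''|\le C\kappa^{-1/4}$. Put $y_i=\omega_i*\theta$ and

$$\Psi_N^2\propto\frac{z^N}{N!}e^{-2\mathcal U},\qquad \mathcal U=\sum_{j<k}u_+(x_{jk})+n\int[\Xi(y_1)-\Xi(y_2)].$$

Let $D_x$ denote the increment on adding a particle at $x$, and put $p(x)=ze^{-2D_x\mathcal U}$. For a configuration $X$,

$$\mathbb E\sum_jg(x_j,X\setminus x_j)=\mathbb E\int p(x)g(x,X)\,dx. \tag{35}$$

The integral term of $\mathcal U$ has increments of size at most $2\kappa^{1/4}(\|\omega_1\|_1+\|\omega_2\|_1)=o(1)$. Thus $p\le2z$, and $n_m\le(2z)^me^{-2u_+(x_{12})}$. The mean density is at least $\frac z2(1-CzR^2)$. By continuity it equals $n$ for some $z\le4n$. Since $e^{-2u_+}\le C\varphi^2$, the state is admissible.

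Let $\mathcal L$ be the generator of the form $\mathbb E\int p|D_xf|^2$, and put $m(x,y)=1-e^{-2D_xD_y\mathcal U}$. Applying Eq. (35) twice gives the Bochner identity [15]

$$\mathbb E(\mathcal Lf)^2=\mathbb E\int p|D_xf|^2+\mathbb E\iint p(x)p(y)\big[(1-m)|D_xD_yf|^2+m\,D_xf\,D_yf\big].$$

By Taylor's formula, $m$ is the sum of the positive semidefinite kernel

$$\frac2n\int\Xi''(y_1(x'))\,\omega_1(x'-x)\,\omega_1(x'-y)\,dx'$$

and a remainder bounded by a deterministic even kernel $\varrho(x-y)$. By Eq. (34),

$$n\|\varrho\|_1\le C\big(\kappa^{2\delta}+\kappa^{-1/4}n^{-1}\|\omega_1\|_\infty\|\omega_1\|_1^2+R^{-1}\|\omega_1\|_1^2\big)=o(1).$$

The three terms come, respectively, from $u_+$ and $\omega_2$, from $\Xi'''$, and from expanding the exponential. Since $m\le1$ and $p\le8n$, Schur's test gives $\mathbb E(\mathcal Lf)^2\ge\frac12\mathbb E\int p|D_xf|^2$.

Only constants have all increments zero, so the spectral gap is at least $1/2$:

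$$\operatorname{Var}f\le16n\,\mathbb E\int|D_xf|^2dx. \tag{36}$$

Apply this successively to the powers $1,2,4,\dots$ of the centered variable $K*\theta(0)$. For every $q<\infty$ we obtain

$$\|K*\theta\|_q\le C_q\big(n^{-1/2}\|K\|_2+n^{-1}\|K\|_\infty\big).$$

This has three consequences.

First, $\|y_i\|_q\le C_qR^{-1/2}$, so $|y_i|>\kappa^{1/4}$ has negligible probability. Since

$$B_j+\nabla_j\mathcal U=\big[\nabla\omega_1*(\Xi'(y_1)-y_1)-\nabla\omega_2*(\Xi'(y_2)-y_2)\big](x_j),$$

$\mathcal F$ is negligible.

Second, $\|Q\|_q\le C_q(nR^3)^{-1}=C_q\kappa^\delta Q_0$, so $\mathcal B$ is negligible.

Third, $\mathcal I\le Cn\|\Pi_{\ell/2}\theta\|_2^2\le C\ell^{-3}$.

Lemmas 3 and 4 now give $\langle H\rangle/(nV)\le\varepsilon_B+C\kappa^{10/3-20\delta}$. By Eq. (36), $\operatorname{Var}N\le16nV$. Since $H\ge0$, some sector with $N/V\to n$ has energy at most $(1+o(1))\langle H\rangle$. Thus $\varepsilon\le\varepsilon_B+C\kappa^{10/3-20\delta}$. As $\delta$ can be arbitrarily small, Eq. (4) is proved. ∎

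## V. Conclusion

The dressed Bogoliubov integral (3) gives the exact energy up to $O(n^{5/3-\tau})$ for every repulsion satisfying the assumptions of Sec. I. For a tail $Ar^{-s}$ with $3<s<10/3$, the LHY term is multiplied by

$$1-\tfrac{15}4(5+\sigma)I(\sigma)\Lambda+o(\Lambda),\qquad I(\sigma)>0,\qquad \Lambda\propto An^{(s-3)/2}.$$

The absence of shape dependence argued in Ref. [2] therefore holds through the LHY order and fails at the next one. As $s$ approaches 3, Eq. (5) determines arbitrarily many further terms. For $s\ge10/3$, including hard spheres, the theorem gives the two-sided LHY formula with every error exponent $\eta<1/6$.

We expect the first tail term to persist for $10/3\le s<4$, but our remainder is too large to prove this. Nor does it resolve Wu's term: for square-integrable potentials of finite range, the upper bound of Ref. [8] is sharper. No claim is made about the condensate depletion.
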